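# The density problem for subset currents on hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Counting currents of quasiconvex subgroups were known to be projectively dense among subset currents for free groups and surface groups. We prove this for all closed hyperbolic 3-manifold groups, all convex cocompact Kleinian groups and all hyperbolic groups $F_N\rtimes\mathbb Z$. In these cases free subgroups suffice. More generally, for a cubulated hyperbolic group, currents of free subgroups are projectively dense if and only if the $L^2$-Betti numbers of all quasiconvex subgroups vanish above degree one. We also show that the density problem has a negative answer for general hyperbolic groups, even if linear combinations of counting currents are allowed.

## 1. Introduction

Let $G$ be a non-elementary hyperbolic group. Let $\mathcal C$ be the locally compact space of closed subsets of $\partial G$ with at least two points, with the Hausdorff topology. A *subset current* is a $G$-invariant Radon measure on $\mathcal C$. Subset currents form a cone $\mathrm{SC}(G)$ with the weak-\* topology. An infinite quasiconvex subgroup $H$ with limit set $\Lambda H$ has the *counting current*
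$$\eta_H=\sum_{gH\in G/H}\delta_{g\Lambda H}.$$
In particular $\eta_G=\delta_{\partial G}$. For finite $H$ put $\eta_H=0$. A current $c\,\eta_H$ with $c\ge0$ is *rational*. We call it *free rational* if $H$ can be chosen free.

The density problem, raised by Kapovich and Nagnibeda [KN], asks whether rational currents are dense. In other words, is $\mathrm{SC}(G)$ a completion of the set of weighted quasiconvex subgroups?

### Previous results

* Bonahon [Bon] proved that every current supported on two-point sets is a limit of rational currents of cyclic subgroups.
* Kapovich and Nagnibeda [KN] proved density for free groups, using work of Bowen and Elek. Kapovich [K1] gave a direct proof through his integral weight realization theorem.
* Sasaki [S2] proved density for closed surface groups, and showed that density passes to finite-index overgroups.

To my knowledge no other case was known; the recent paper [K2] lists only free and surface groups. Sasaki [S2, §1.2] records three open questions for general $G$. Are rational currents dense? Is their nonnegative span dense? Are they dense in their span?

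### New results

Call $G$ *cubulated* if it acts properly and cocompactly on a CAT(0) cube complex.

**Theorem A.** *Let $G$ be a non-elementary cubulated hyperbolic group. Free rational currents are dense in $\mathrm{SC}(G)$ if and only if $b_i^{(2)}(H)=0$ for every quasiconvex $H\le G$ and every $i\ge2$.*

**Corollary B.** *Free rational currents, and hence rational currents, are dense for all non-elementary groups in the following classes:*

1. *convex cocompact subgroups of $\mathrm{PSL}_2(\mathbb C)$, including cocompact lattices;*
2. *hyperbolic groups $F_N\rtimes\mathbb Z$;*
3. *cubulated hyperbolic one-relator groups, including all one-relator groups with torsion.*

*For the fundamental group of a closed real hyperbolic $n$-manifold, free rational currents are dense if and only if $n\le3$. For a non-elementary cubulated hyperbolic group with $\mathrm{cd}_{\mathbb Q}\le2$, they are dense if and only if the group is virtually free-by-cyclic.*

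For example, let $\Delta$ be any non-elementary convex cocompact Kleinian group. Haar measure on $\mathrm{PSL}_2(\mathbb C)/\Delta$ pushes forward under $g\mapsto g\Lambda\Delta$ to a subset current on every cocompact lattice. So every cocompact lattice has Schottky subgroups whose limit sets imitate $\Lambda\Delta$ statistically, even when $\Lambda\Delta$ is a Sierpiński carpet. Compare Bowen [Bow] for free $\Delta$.

In general, all three of Sasaki's questions have negative answers.

**Theorem C.**

1. *If $G$ is any infinite hyperbolic group with property (T), and $g\in G$ has infinite order, then $\eta_G+\eta_{\langle g\rangle}$ is not a limit of rational currents.*
2. *There is a torsion-free hyperbolic group $G_0$ for which the span of the rational currents is not dense. The same holds for every hyperbolic group containing $G_0$ as a quasiconvex subgroup.*

The positive results rest on two further theorems. Say that $G$ is *approximated by* a family $\mathcal H$ of quasiconvex subgroups if $\eta_G$ is a limit of finite nonnegative combinations of the $\eta_H$, $H\in\mathcal H$.

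**Theorem D.** *If a non-elementary hyperbolic group $G$ is approximated by $\mathcal H$, then the currents induced from members of $\mathcal H$ are dense in $\mathrm{SC}(G)$. In particular, free rational currents are dense if and only if $G$ is approximated by its free quasiconvex subgroups.*

Thus it is enough to approximate the single current $\eta_G$.

**Theorem E.** *Let $G$ be a non-elementary cubulated hyperbolic group, and let $N\trianglelefteq G$ have amenable quotient. Then $G$ is approximated by the quasiconvex subgroups of $G$ contained in $N$.*

Here $N$ may be badly distorted, as the fibre group of a hyperbolic 3-manifold is. The point is to find Følner sets that are also convex.

**Sources of ideas.** Approximating the ambient group by free subgroups is Sasaki's strategy for surfaces [S2], and he introduced intersections of subset currents [S1]. We use the mass transport principle [BLPS], a variant of the canonical completion of Haglund and Wise [HW], and a variant of the Følner argument of Cheeger and Gromov [CG]. Theorem E is related to the absence of growth gaps in special cube complexes [LW]. For approximation of representations and probability-preserving actions of similar classes of groups, see [FW].

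I do not decide whether non-free rational currents can give density when the condition of Theorem A fails, for instance for hyperbolic 4-manifolds.

## 2. Preliminaries

Fix a Cayley graph of $G$ and a visual metric on $\partial G$. Put $\bar G=G\cup\partial G$. Choose $\delta$ so that geodesic triangles and bigons with vertices in $\bar G$ are $\delta$-slim. For $S\in\mathcal C$, let $\operatorname{hull}(S)\subseteq G$ be the set of vertices on geodesic lines with both ends in $S$. We use two standard facts.

**(H1)** The sets $\{S:\operatorname{diam}S\ge c\}$, $c>0$, are compact, and every compact subset of $\mathcal C$ lies in one of them. The set $D=\{S:1\in\operatorname{hull}(S)\}$ is compact, and finitely many of its translates cover any given compact set.

**(H2)** If $x_j$ lies on a line with ends $a_j,b_j$ and $x_j\to\xi\in\partial G$, then $a_j\to\xi$ or $b_j\to\xi$ along a subsequence. The closure of $\operatorname{hull}(S)$ is $\operatorname{hull}(S)\cup S$, and $\{(S,x):x\in\operatorname{hull}(S)\cup S\}$ is closed in $\mathcal C\times\bar G$.

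We extend each $f\in C_c(\mathcal C)$ by zero to sets with fewer than two points.

For an infinite quasiconvex subgroup $H$, identify $\partial H$ with $\Lambda H$. *Induction* is the map
$$\iota_H:\mathrm{SC}(H)\to\mathrm{SC}(G),\qquad \iota_H(\nu)=\sum_{gH\in G/H}g_*\nu .$$
It is linear and continuous [S2, Theorem 4.3], and it sends the counting current of $K\le H$ to the counting current of $K\le G$.

Approximation is therefore **transitive**: if $G$ is approximated by $\mathcal H$, and each infinite $H\in\mathcal H$ is approximated by $\mathcal K_H$, then $G$ is approximated by $\bigcup\mathcal K_H$. Also, $G$ is approximated by any finite-index subgroup $H$, since $\eta_H=[G:H]\eta_G$.

**Lemma 2.1.** *If $G$ is approximated by $\mathcal H$, then $c_n\eta_{H_n}\to\eta_G$ for some $H_n\in\mathcal H$ and $c_n>0$.*

*Proof.* Choose $\chi\in C_c(\mathcal C)$ with $\chi\ge0$ and $\chi=1$ on $D$. Put
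$$v(\lambda)=\int\chi\,d\lambda,\qquad w(\lambda)=\int\chi(S)\,d_{\rm Haus}(S,\partial G)\,d\lambda(S).$$
By (H1), $v$ is positive on nonzero currents and $\{v=1\}$ is compact. The only zero of $w$ on this set is $\eta_G$. Along combinations converging to $\eta_G$ we have $w/v\to0$. Each combination has a nonzero summand whose ratio $w/v$ is no larger. Normalize these summands to have $v=1$. ∎

Call a current *branching* if almost every $S$ has at least three points.

**Lemma 2.2.** *Branching currents are dense in $\mathrm{SC}(G)$.*

*Proof.* Their closure is a convex cone, and every current is the sum of a branching current and a current on two-point sets. By Bonahon's theorem it suffices to approximate $\eta_{\langle g\rangle}$.

By ping-pong, some power $a$ of $g$ belongs to a basis $\{a,b\}$ of a quasiconvex free subgroup $F$. The Stallings graph of $\langle a^n,b\rangle$ is an $n$-cycle with one loop attached. Cylinder weights count occurrences in Stallings graphs [K1, §2], so $\frac1n\eta_{\langle a^n,b\rangle}\to\eta_{\langle a\rangle}$ in $\mathrm{SC}(F)$. Apply $\iota_F$. ∎

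## 3. Proof of Theorem D

We will intersect a given current with currents close to $\eta_G$. Intersection of closed sets is far from continuous, but invariance prevents any loss in the limit.

Let $\mathcal P$ be the space of pairs $(S,Z)$, where $S\in\mathcal C$ and $Z$ is either a nonempty closed subset of $S$ or a one-point subset of $\operatorname{hull}(S)$. For $Z$ we use the Hausdorff topology on closed subsets of $\bar G$. By (H2), $\mathcal P$ is locally compact and the projection $\mathcal P\to\mathcal C$ is proper.

**Lemma 3.1.** *Let $\rho$ be a $G$-invariant Radon measure on $\mathcal P$ such that $|S|\ge3$ almost everywhere. Then $Z=S$ almost everywhere.*

*Proof.* For a diagonally invariant Borel function $F\ge0$ on $\mathcal P\times G\times G$, invariance of $\rho$ gives the mass transport identity
$$\int\sum_yF(p,1,y)\,d\rho(p)=\int\sum_xF(p,x,1)\,d\rho(p).\tag{1}$$
Read $F(p,x,y)$ as the mass sent from $x$ to $y$. If only vertices of $\operatorname{hull}(S)$ send mass, and each sends at most $M$, then both sides are at most $M\rho\{S\in D\}<\infty$.

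*Step 1.* Let $p\mapsto B(p)$ be an equivariant Borel assignment of nonempty subsets of $G$, defined on an invariant Borel set. We claim that $S\subseteq\overline{B(p)}$ almost everywhere on that set.

Let each $x\in\operatorname{hull}(S)$ divide a unit mass equally among its nearest points in $B=B(p)$. By (1), for almost every $p$ each vertex receives finite mass.

Suppose that $\xi\in S\setminus\bar B$. Choose $x_j\in\operatorname{hull}(S)$ tending to $\xi$, and let $b_j$ be any nearest point of $B$ to $x_j$. Since $\xi\notin\bar B$, the Gromov products $(x_j|b_j)_1$ are bounded, so
$$d(x_j,b_j)\ge|x_j|+|b_j|-O(1).$$
On the other hand, $d(x_j,b_j)\le|x_j|+d(1,B)$. Thus all the $x_j$ send their mass into one finite set, which receives infinite mass. This proves the claim.

*Step 2.* Taking $B=Z$ shows that the case $Z\subseteq G$ has measure zero. Taking $B=\operatorname{hull}(Z)$ shows that $Z=S$ almost everywhere on $\{|Z|\ge2\}$.

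Next let $B$ be the set of vertices within $\delta+1$ of all three sides of some ideal triangle with distinct vertices in $S$. This set is nonempty. If points of $B$ converge to $\xi$, then by (H2) at least two vertices of the corresponding triangles converge to $\xi$ along a subsequence. Hence, by Step 1, almost every $S$ has no isolated points.

*Step 3.* It remains to exclude $Z=\{\zeta\}$ with $\zeta\in S$. In this case let $V\ne\emptyset$ be the set of vertices on lines from $S\setminus\{\zeta\}$ to $\zeta$. Let $F_k(p,x,y)=1$ if $x,y\in V$, $d(x,y)=k$, and $y$ lies within $\delta$ of a ray from $x$ to $\zeta$. Let $F_k=0$ otherwise.

For given $x$ and $k$, all such $y$ lie in a ball of radius $4\delta$. So both sides of (1) are bounded independently of $k$.

Let $y\in V$ lie on a line from $\xi_0\in S$ to $\zeta$. By slimness, for every $\xi$ close enough to $\xi_0$, a line from $\xi$ to $\zeta$ passes within $\delta$ of $y$. Given $m$, choose $m$ distinct such points $\xi_1,\dots,\xi_m\in S$, using Step 2. For large $k$, the line from $\xi_l$ to $\zeta$ contains a vertex $x_l$ on the side of $\xi_l$ with $d(x_l,y)=k$, and these $m$ vertices are distinct. Each sends a unit mass to $y$.

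So the mass received by $y$ tends to infinity with $k$. By Fatou's lemma, the set where $Z$ is a single boundary point and $1\in V$ is null. Its translates cover the remaining case. ∎

**Lemma 3.2.** *Let $\mu$ be a branching current. Let $\rho_n$ be measures on $\mathcal P$ with first marginal $\mu$, such that $g_*\rho_n-\rho_n\to0$ weak-\* for every $g\in G$. Then*
$$\int f(Z)\,d\rho_n\longrightarrow\int f\,d\mu\qquad\text{for all }f\in C_c(\mathcal C).$$

*Proof.* The sequence $\rho_n$ is precompact. Every limit is invariant, and has first marginal $\mu$ because the projection is proper. By Lemma 3.1 the limit is the image of $\mu$ under $S\mapsto(S,S)$. The function $(S,Z)\mapsto f(Z)$ is continuous. It has compact support because $\operatorname{diam}S\ge\operatorname{diam}Z$ wherever it is nonzero. ∎

**Proposition 3.3.** *If $\mu$ is branching and $\lambda_n\to\eta_G$ in $\mathrm{SC}(G)$, then*
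$$\iint f(S\cap T)\,d\mu(S)\,d\lambda_n(T)\longrightarrow\int f\,d\mu\qquad\text{for all }f\in C_c(\mathcal C).$$

*Proof.* Choose $0<c\le\operatorname{diam}\partial G$ such that $f$ is supported in $\{\operatorname{diam}\ge c\}$. Choose $\chi\in C_c(\mathcal C)$ with $0\le\chi\le1$ and $\chi=1$ on that set. Since $\lambda_n\to\delta_{\partial G}$,
$$a_n:=\int\chi\,d\lambda_n\to1,\qquad\int|\chi(g^{-1}T)-\chi(T)|\,d\lambda_n(T)\to0\quad(g\in G).\tag{2}$$
Hence the probability measures $\pi_n=a_n^{-1}\chi\lambda_n$ satisfy $\|g_*\pi_n-\pi_n\|\to0$ in total variation.

Given $(S,T)$, put $Z=S\cap T$ if this set is nonempty. Otherwise the points of $\operatorname{hull}(S)$ nearest to $\operatorname{hull}(T)$ form a finite set, by (H2). In that case let $Z$ consist of one of them, chosen uniformly. This rule is Borel and equivariant.

Let $\rho_n$ be the distribution of $(S,Z)$ under $\mu\times\pi_n$. These measures satisfy the hypotheses of Lemma 3.2. Since $\chi(T)=1$ whenever $f(S\cap T)\ne0$, the double integral equals $a_n\int f(Z)\,d\rho_n$. ∎

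*Proof of Theorem D.* By Lemma 2.1, choose $H_n\in\mathcal H$ with $\lambda_n=c_n\eta_{H_n}\to\eta_G$. By Lemma 2.2 it suffices to approximate a branching current $\mu$.

Let $\nu_n$ be the image of $\mu$ under $S\mapsto S\cap\Lambda H_n$, discarding sets with fewer than two points. It is $H_n$-invariant. It is locally finite because intersection does not increase diameter. So $\nu_n\in\mathrm{SC}(H_n)$. By invariance of $\mu$,
$$\int f\,d\,\iota_{H_n}(c_n\nu_n)=c_n\sum_{gH_n}\int f(S\cap g\Lambda H_n)\,d\mu(S)=\iint f(S\cap T)\,d\mu\,d\lambda_n .$$
Proposition 3.3 gives $\iota_{H_n}(c_n\nu_n)\to\mu$.

If $H_n$ is free, rational currents are dense in $\mathrm{SC}(H_n)$ by [KN, K1]. Then $\iota_{H_n}(c_n\nu_n)$ is a limit of free rational currents, and hence so is $\mu$. The converse is immediate. ∎

## 4. Proof of Theorem E

By Agol's theorem [A2], a cubulated hyperbolic group has a finite-index subgroup that is *compact special*. This means that it is the fundamental group of a compact cube complex admitting a local isometry to the Salvetti complex of a finite graph [HW].

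### Labelled complexes and partial covers

Fix a finite simplicial graph of *labels*, and write $i\sim j$ for adjacency. A *labelled complex* is a compact nonpositively curved cube complex, possibly disconnected, whose edges are labelled so that:

* the half-edges at a vertex have distinct labels;
* opposite sides of a square have the same label;
* two half-edges at a vertex span a square if and only if their labels are adjacent.

The cubical subdivision of a Salvetti complex is labelled. Give the two halves of the circle $a$, and the edges parallel to them, the labels $(a,1)$ and $(a,2)$. Declare $(a,k)\sim(b,l)$ when $a$ and $b$ are distinct commuting generators. The three conditions pull back under local isometries. So every compact special group is the fundamental group of a labelled complex.

Write $x\cdot i$ for the other end of the $i$-edge at a vertex $x$, if there is one. Labelled complexes satisfy:

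**(S)** If $i\sim j$ and both $x\cdot i$ and $x\cdot j$ are defined, then $x\cdot i\cdot j$ and $x\cdot j\cdot i$ are defined and equal.

A *partial cover of degree $d\ge1$* of a labelled complex $X$ is a local isometry $Y\to X$ under which every vertex has exactly $d$ preimages. We allow $Y$ to be disconnected.

To construct one, it suffices to give a $d$-to-one map $Y^0\to X^0$ and partial involutions $y\mapsto y\cdot i$ that cover those of $X$ and satisfy (S). Indeed, attach a cube to every lift of the 1-skeleton of a cube of $X$. By (S), if the edges at one corner of a cube lift at $y$, then its whole 1-skeleton lifts. Links therefore map injectively onto full subcomplexes, which is the condition for a local isometry.

If the edge $e$ of $X$ has $d_e$ lifts, define the *defect*
$$\operatorname{def}(Y)=\sum_e(1-d_e/d).$$

A *cocycle* $\omega$ on $X$ with values in a group $A$ assigns elements of $A$ to oriented edges, with $\omega(\bar e)=\omega(e)^{-1}$ and trivial product around each square. We say that $Y$ *kills* $\omega$ if there is $h:Y^0\to A$ such that
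$$h(y')=h(y)\,\omega(e)\quad\text{for every edge }y\to y'\text{ over }e .$$

**Proposition 4.1.** *Let $\omega$ be a cocycle on a labelled complex $X$ with values in an amenable group $A$. Then $X$ has partial covers of arbitrarily small defect that kill $\omega$.*

*Proof.* We induct on the number of labels occurring in $X$. If there are none, take $Y=X$.

Otherwise fix an occurring label $s$. Delete the $s$-edges and all cubes containing them. This leaves a labelled complex $X_0$ with the same vertex set $V$. Given $\varepsilon>0$, choose by induction a partial cover $Y_0\to X_0$ of defect at most $\varepsilon$ that kills $\omega|_{X_0}$, by a function $h_0$. Let $m$ be the number of edges of $X$.

*Step 1: restore the $s$-edges.* Let $\Omega$ be the finite set of all sections $u:V\to Y_0^0$. Call $u$ *$i$-movable* if $u(v)\cdot i$ is defined for every $v$ that has an $i$-edge in $X_0$. In that case define $\tau_iu\in\Omega$ by
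$$(\tau_iu)(v\cdot i)=u(v)\cdot i\quad\text{for such }v,\qquad(\tau_iu)(v)=u(v)\quad\text{for all other }v .$$
Each $\tau_i$ is a partial involution of $\Omega$, and $\tau_s$ is the identity.

The maps $\tau_i$ satisfy (S). To see this, let $i\sim j$, and let $u$ be both $i$-movable and $j$-movable. By (S) in $X_0$, each component of the graph formed by $V$ and the $i$- and $j$-edges of $X_0$ is a vertex, a single edge, or the boundary of a square. Over a component of the first two kinds, at least one of the two operations does nothing. Over the third kind, apply (S) in $Y_0$ to each $u(v)$. Thus $\tau_j\tau_iu$ and $\tau_i\tau_ju$ are defined and equal.

We obtain a partial cover $Y_1\to X$ with vertex set $V\times\Omega$ by setting
$$(x,u)\cdot i=(x\cdot i,\ \tau_iu)$$
whenever $x\cdot i$ is defined in $X$ and $u$ is $i$-movable. Each edge has two ends, so the proportion of sections that are not $i$-movable is at most $2\operatorname{def}(Y_0)$. Hence $\operatorname{def}(Y_1)\le2m\varepsilon$.

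Put $h_1(x,u)=h_0(u(x))$. For an edge $y\to y'$ of $Y_1$ over $e$, put
$$\omega'(y\to y')=h_1(y)\,\omega(e)\,h_1(y')^{-1}.$$
This is a cocycle on $Y_1$. For $i\ne s$, the map $(x,u)\mapsto u(x)$ sends $i$-edges of $Y_1$ to $i$-edges of $Y_0$ over the same edges of $X_0$. So $\omega'=1$ on all edges not labelled $s$. Since $s\not\sim s$, the cocycle condition shows that $\omega'$ takes equal values on parallel $s$-edges of a square.

*Step 2: cut along $s$-edges.* By amenability, choose a finite nonempty set $\Phi\subseteq A$ with $|\Phi a\setminus\Phi|\le\varepsilon|\Phi|$ for each of the finitely many values $a$ of $\omega'$. On $Y_1^0\times\Phi$ set
$$(y,\phi)\cdot i=\bigl(y\cdot i,\ \phi\,\omega'(y\to y\cdot i)\bigr)$$
whenever $y\cdot i$ is defined and the second coordinate lies in $\Phi$. The two properties of $\omega'$ just established give (S).

The resulting partial cover of $X$ has defect at most $3m\varepsilon$. It kills $\omega$ by the function $h(y,\phi)=\phi\,h_1(y)$. ∎

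### From partial covers to currents

*Proof of Theorem E.* After passing to a finite-index subgroup, assume that $G=\pi_1X$ for a connected labelled complex $X$. Represent $G\to G/N$ by a cocycle $\omega$. Take partial covers $Y_n\to X$ that kill $\omega$, with degrees $d_n$ and defects $\varepsilon_n\to0$.

The universal cover of a component of $Y_n$ embeds in $\tilde X$ as a convex subcomplex. The fundamental groups of the components are therefore quasiconvex subgroups $H_{n,j}\le G$, defined up to conjugacy. They lie in $N$ because $Y_n$ kills $\omega$. We show that
$$\lambda_n=\frac1{d_n}\sum_j\eta_{H_{n,j}}\longrightarrow\eta_G .$$

Let $\mathcal E_n=\bigsqcup_jG/H_{n,j}$, regarded as the family of all translates $C$ of these convex subcomplexes, with multiplicity. Then
$$\int f\,d\lambda_n=\frac1{d_n}\sum_{C\in\mathcal E_n}f(\partial C).$$
For a vertex $p$ of $\tilde X$, let $\mathcal E_n(p)$ consist of the members containing $p$. They correspond to the vertices of $Y_n$ over the image of $p$. Likewise, the members containing a given edge correspond to the lifts of its image. Hence, in the edge-path metric,
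$$|\mathcal E_n(p)|=d_n,\qquad|\mathcal E_n(p)\setminus\mathcal E_n(q)|\le\varepsilon_nd_n\,d(p,q).\tag{3}$$

Fix a vertex $o$. By (3), the uniform probability measures on $\mathcal E_n(o)$ are asymptotically $G$-invariant in total variation. If $C$ is unbounded, put $Z=\partial C$. If $C$ is bounded, put $Z=\{g\}$, with $g$ uniform among the finitely many elements minimizing $d(go,C)$. Lemma 3.2, applied to $\mu=\eta_G$ and the distribution of $(\partial G,Z)$, gives
$$\frac1{d_n}\sum_{C\in\mathcal E_n(o)}f(\partial C)\longrightarrow f(\partial G).$$

If $f(\partial C)\ne0$, then by convexity $C$ meets a ball about $o$ whose radius depends only on $f$. By (3), only $O(\varepsilon_nd_n)$ such $C$ lie outside $\mathcal E_n(o)$. Thus $\int f\,d\lambda_n\to f(\partial G)$. ∎

If $G$ is compact special, the subgroups $H_{n,j}$ in this proof are again compact special, since local isometries compose.

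## 5. The $L^2$ obstruction

Let $K$ act freely and cocompactly on a contractible simplicial complex $E$, and fix $i\ge2$. Choose representatives $\sigma_1,\dots,\sigma_r$ for the orbits of $i$-simplices, and say that $k\sigma_j$ is *based at* $k$. Fix a word metric on $K$. Choose $R$ so that intersecting $i$-simplices are based within distance $R$ of each other. For $A\subseteq K$ put
$$\partial_RA=\{a\in A:d(a,K\setminus A)\le R\}.$$

**Lemma 5.1.** *Let $m$ be a $K$-invariant $\sigma$-finite measure on subsets of $K$, almost all of which have asymptotic dimension at most one. Then*
$$b_i^{(2)}(K)\;m\{A:1\in A\}\le r\;m\{A:1\in\partial_RA\}.$$

*Proof.* Let $P$ be the orthogonal projection of $\ell^2$ $i$-chains onto harmonic chains. Then $b_i^{(2)}(K)=\sum_j\|P\sigma_j\|^2$. Write $\ell^2(B)$ for the chains supported on simplices based in $B$, and $z_B$ for the component of a chain $z$ in this subspace.

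Let $A$ have asymptotic dimension at most one. *We claim that a harmonic chain $z$ with $z_{\partial_RA}=0$ has $z_A=0$.*

The supports of $z_A$ and $z-z_A$ are disjoint, so $z_A$ is a cycle. Partition $A$ into two families $\mathcal U,\mathcal V$ of uniformly bounded sets, with distinct members of the same family more than $R$ apart. For $U\in\mathcal U$ and $V\in\mathcal V$, let $c_{UV}$ be the restriction of $\partial z_U$ to faces of simplices based in $V$. Then
$$\partial z_U=\sum_Vc_{UV},\qquad\partial z_V=-\sum_Uc_{UV}.$$
For fixed $U$ the chains $c_{UV}$ have disjoint closed supports, so each is a cycle.

Since $i-1\ge1$, contractibility and cocompactness give chains $d_{UV}$ with $\partial d_{UV}=c_{UV}$. We may choose them supported uniformly near $U$, with $\|d_{UV}\|\le C\|c_{UV}\|$ for a constant $C$. The finite cycles
$$z_U-\sum_Vd_{UV},\qquad z_V+\sum_Ud_{UV}$$
have bounded overlap and square-summable norms, and their sum is $z_A$. They are boundaries, so they are orthogonal to $z$. Thus $\|z_A\|^2=\langle z,z_A\rangle=0$, proving the claim.

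The claim says that $P\ell^2(\partial_RA)$ and $P\ell^2(A)$ have the same closure. Let $W_A$ be the partial isometry in the polar decomposition of $P|_{\ell^2(\partial_RA)}$. Its range consists of harmonic chains and contains $P\sigma$ for every $\sigma$ based in $A$. Hence $\|W_A^*\sigma\|=\|P\sigma\|$ for these $\sigma$.

Let $a\in A$ send to $a'\in\partial_RA$ the mass
$$\sum_{j,l}|\langle W_A(a'\sigma_l),a\sigma_j\rangle|^2 .$$
This rule is Borel and equivariant. Each $a\in A$ sends exactly $b_i^{(2)}(K)$, and each $a'\in\partial_RA$ receives at most $r$. Apply the mass transport identity. ∎

**Proposition 5.2.** *Suppose that a non-elementary hyperbolic group $G$ is approximated by its free quasiconvex subgroups.*

1. *Every subgroup $K\le G$ with a finite classifying space has $b_i^{(2)}(K)=0$ for all $i\ge2$.*
2. *If $G$ is a cocompact lattice in $L=\mathrm{Isom}(\mathbb H^d)$, the same holds for every discrete $K\le L$ with a finite classifying space.*

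*Proof.* Take $\lambda_n=c_n\eta_{H_n}\to\eta_G$ with $H_n$ free. Choose $\chi\in C_c(\mathcal C)$ with $0\le\chi\le1$ and $\chi(\partial G)=1$.

(1) Let $m_n$ be the image of $\lambda_n\times\mathrm{Leb}_{(0,1)}$ under
$$(T,t)\mapsto A(T,t)=\{k\in K:\chi(k^{-1}T)>t\},$$
with the empty set discarded. By (H1), $A(T,t)$ lies in a bounded neighbourhood of $\operatorname{hull}(T)$, which is quasi-isometric to a tree. The inclusion $K\to G$ is a coarse embedding, so $A(T,t)$ has asymptotic dimension at most one. As in (2),
$$m_n\{1\in A\}=\int\chi\,d\lambda_n\to1,\qquad m_n\{1\in\partial_RA\}\le\sum_{|k|\le R}\int|\chi(T)-\chi(k^{-1}T)|\,d\lambda_n\to0 .$$
Lemma 5.1 now gives $b_i^{(2)}(K)=0$.

(2) Replace $\lambda_n$ by its average $\int_{L/G}g_*\lambda_n\,dg$ over the invariant probability measure. These averages are $L$-invariant. They still converge to $\delta_{\partial G}$, by bounded convergence over a relatively compact fundamental domain. They are supported on translates of $\Lambda H_n$, whose convex hulls in $\mathbb H^d$ are quasi-isometric to trees. An orbit map $K\to\mathbb H^d$ is a coarse embedding, so the argument for (1) applies. ∎

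## 6. Proofs of Theorem A and Corollary B

We use the following theorem of Fisher [F, Theorem E], which extends work of Kielak and Linton [KL].

> Let $H$ be a nontrivial RFRS group of type $\mathrm{FP}_{n-1}(\mathbb Q)$ with $\mathrm{cd}_{\mathbb Q}H=n$ and $b_n^{(2)}(H)=0$. Then a finite-index subgroup of $H$ maps onto $\mathbb Z$ with kernel of rational cohomological dimension $n-1$.

Compact special groups have finite classifying spaces, and they are virtually RFRS [A1, HW].

*Proof of Theorem A.* Suppose that free rational currents are dense. Since $G$ is virtually torsion-free, each quasiconvex subgroup has a finite-index subgroup with a finite classifying space. Proposition 5.2(1) and multiplicativity of $L^2$-Betti numbers give the required vanishing.

Conversely, assume the vanishing. We show that every nontrivial compact special quasiconvex subgroup $H\le G$ is approximated by its free quasiconvex subgroups. We induct on $n=\mathrm{cd}_{\mathbb Q}H$.

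If $n=1$, then $H$, being torsion-free, is free [Du]. If $n\ge2$, Fisher's theorem gives a finite-index subgroup $H'\le H$ and a map $H'\to\mathbb Z$ whose kernel $N$ has $\mathrm{cd}_{\mathbb Q}N=n-1$. By Theorem E and the remark after its proof, $H'$ is approximated by compact special quasiconvex subgroups contained in $N$. These have smaller dimension, so induction and transitivity apply.

Taking $H$ of finite index shows that $G$ is approximated by free quasiconvex subgroups. Theorem D finishes the proof. ∎

*Proof of Corollary B.* Convex cocompact Kleinian groups are virtually compact special, by [BW, A2] in the cocompact case and by [W] otherwise. Every infinite quasiconvex subgroup is virtually the fundamental group of a compact orientable aspherical 3-manifold. Its $L^2$-Betti numbers therefore vanish above degree one [LL]. Theorem A applies to a compact special subgroup of finite index, and Theorem D transfers the conclusion to the whole group. This proves (1).

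Theorems D and E give density for every cubulated hyperbolic group that is virtually free-by-cyclic. Hyperbolic groups $F_N\rtimes\mathbb Z$ are cubulated [HaW], which proves (2).

A cubulated hyperbolic group with $\mathrm{cd}_{\mathbb Q}\le2$ is virtually free-by-cyclic if and only if $b_2^{(2)}=0$ [KL]. Together with Theorem A, this proves the last assertion of the corollary. One-relator groups have $\mathrm{cd}_{\mathbb Q}\le2$ and $b_2^{(2)}=0$ [DL], and those with torsion are hyperbolic and cubulated [W]. This proves (3).

For closed hyperbolic $n$-manifolds with $n\le3$, density follows from (1), after passing to the orientation cover if necessary. If $n\ge4$, then $\mathrm{Isom}(\mathbb H^n)$ contains the fundamental group $K$ of a closed hyperbolic 4-manifold as a discrete subgroup. Since $b_2^{(2)}(K)>0$ [Lü, Theorem 1.62], Proposition 5.2(2) shows that free rational currents are not dense. ∎

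## 7. Proof of Theorem C

If a group $N$ has property (T), there are a finite set $\Sigma\subseteq N$ and a constant $C$ such that
$$\|v-P_Nv\|^2\le C\sum_{s\in\Sigma}\|sv-v\|^2\tag{4}$$
in every unitary representation. Here $P_N$ is the projection onto the invariant vectors.

For infinite quasiconvex $H\le G$, send $f\in C_c(\mathcal C)$ to the vector $gH\mapsto f(g\Lambda H)$ in $\ell^2(G/H)$. This map is equivariant, and the norm of the image is $\|f\|_{L^2(\eta_H)}$.

**Part 1.** Suppose that $c_n\eta_{H_n}\to\mu=\eta_G+\eta_{\langle g\rangle}$. Since $\mu$ is not a multiple of $\eta_G$, eventually $H_n$ has infinite index. Then $\ell^2(G/H_n)$ has no nonzero invariant vectors. Apply (4) with $N=G$ and pass to the limit:
$$\|f\|_{L^2(\mu)}^2\le C\sum_{s\in\Sigma}\|sf-f\|_{L^2(\mu)}^2\qquad(f\in C_c(\mathcal C)).$$
By density this holds for all $f\in L^2(\mu)$. But the indicator of the point $\partial G\in\mathcal C$ is a nonzero invariant vector, a contradiction.

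**Part 2.** Ollivier and Wise [OW] proved that every finitely presented group has the form $K/N$, where $K$ is torsion-free hyperbolic and $N$ is an infinite normal subgroup with property (T). Take $K/N$ to be Higman's group, which is infinite and has no proper finite-index subgroup. Put $G_0=K*\langle t\rangle$, and let $G$ be any hyperbolic group containing $G_0$ as a quasiconvex subgroup.

*A constraint on counting currents.* Let $H\le G$ be quasiconvex. We claim that every $N$-invariant vector in $\ell^2(G/H)$ is $K$-invariant.

Such a vector is supported on finite $N$-orbits. If $gH$ has a finite $N$-orbit, then the quasiconvex subgroup $J=K\cap gHg^{-1}$ contains a finite-index subgroup of $N$. Hence $\Lambda J\supseteq\Lambda N=\Lambda K$, so $J$ has finite index in $K$. The choice of $K/N$ forces $NJ=K$. Thus the $N$-orbit of $gH$ is its entire $K$-orbit, which proves the claim.

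For $k\in K$ it follows that $\|kv-v\|\le2\|v-P_Nv\|$. By (4), every counting current $\mu$ therefore satisfies
$$\int|kf-f|^2\,d\mu\le4C\sum_{s\in\Sigma}\int|sf-f|^2\,d\mu\qquad(k\in K,\ f\in C_c(\mathcal C)).\tag{5}$$
Both sides are linear and continuous in $\mu$. So (5) holds throughout the closure of the span of the rational currents. For any $\mu$ in this closure, every $N$-invariant vector in $L^2(\mu)$ is $K$-invariant.

*A current violating the constraint.* Use the Cayley graph of $G_0$ for a finite generating set of $K$ together with $t$. Assign independent fair bits to the cosets in $G_0/N$. Delete the edge $(g,gt)$ when the bit of $gN$ is zero, and keep all other edges. This random subgraph has a $G_0$-invariant law.

Each $t$-edge separates the Cayley graph, so each component $Q$ of the subgraph is convex. Its vertex set is a union of left cosets of $K$. Define
$$\mu_0=\mathbb E\sum_Q\delta_{\partial Q}.$$
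This invariant measure is locally finite: a component with $\operatorname{diam}\partial Q\ge c$ meets a fixed finite ball, and distinct components are disjoint. Hence $\mu_0\in\mathrm{SC}(G_0)$.

Let $U=\{S:S\supseteq\Lambda K\cup t\Lambda K\}$. By convexity, $\partial Q\supseteq g\Lambda K$ if and only if $Q\supseteq gK$. So, for $k\in K$, we have $\partial Q\in kU$ exactly when $Q$ contains $1$ and the bit of $kN$ is one. Therefore $\mu_0(U)=\frac12$ and
$$\mu_0(kU\,\triangle\,U)=\begin{cases}0,&k\in N,\\ \frac12,&k\in K\setminus N.\end{cases}$$
Thus $\mathbf 1_U\in L^2(\mu_0)$ is $N$-invariant but not $K$-invariant.

Finally put $\mu=\iota_{G_0}(\mu_0)$, so that $\mu\ge\mu_0$. Multiplication by $(d\mu_0/d\mu)^{1/2}$ is a $G_0$-equivariant isometric embedding of $L^2(\mu_0)$ in $L^2(\mu)$. So $L^2(\mu)$ also has an $N$-invariant vector that is not $K$-invariant. Hence $\mu$ lies outside the closure of the span of the rational currents. ∎
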